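\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bu}{\mathbf u}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On sharp constants in sampling discretization in $L_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an equal-weight discretization theorem for the square norm on subspaces satisfying Nikol'skii's inequality, with the best possible weight for every accuracy. We also find the asymptotically sharp constant in the number of sampling points. The main tool is a discrepancy bound for rank-one matrices with the optimal constant $2$.
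\end{abstract}

\section{Introduction}\label{Int}

Let $(\Omega,\mu)$ be a probability space and let $\|\cdot\|_2$ be the norm of $L_2(\Omega,\mu)$. Throughout, $\{u_i\}_{i=1}^N$ is a real or complex orthonormal system of everywhere defined functions and $X_N$ is its span. Sampling discretization asks for points $\xi^1,\dots,\xi^m\in\Omega$ and weights $\la_j$ such that $\sum_j\la_j|f(\xi^j)|^2$ is close to $\|f\|_2^2$ for all $f\in X_N$. Points may be repeated and are counted with multiplicity.

For equal weights, Limonova and Temlyakov \cite{LT} found the right order of $m$. Our subject is the constants. Section \ref{A} contains the main lemma, Section \ref{B} the discretization theorems, and Section \ref{C} the matching lower bounds.

\subsection{Main results}

{\bf I. Equal weights.} We work under the assumption of \cite{LT}, which is equivalent to the Nikol'skii inequality $\sup|f|\le t\sqrt N\|f\|_2$ on $X_N$.

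{\bf Condition E.} For a constant $t\ge1$ and every $x\in\Omega$,
$$\sum_{i=1}^N|u_i(x)|^2\le t^2N.$$

\begin{Theorem}\label{T1}
Assume Condition E and let $0<\ep<1$. There exist
$$m\le \frac{t^2N}{\ep^2}+\frac N\ep$$
points $\xi^1,\dots,\xi^m\in\Omega$ such that for all $f\in X_N$
\begin{equation}\label{main}
(1-\ep)^2\|f\|_2^2\le\frac{\ep^2}{t^2N}\sum_{j=1}^m|f(\xi^j)|^2\le(1+\ep)^2\|f\|_2^2 .
\end{equation}
\end{Theorem}

In the next theorem the weight is exactly $1/m$.

\begin{Theorem}\label{T2}
For every $\eta>0$ there is $\delta_0>0$, depending only on $\eta$, with the following property. Under Condition E, for $0<\delta\le\delta_0$ there exist $m\le(4+\eta)(t^2N+1)\delta^{-2}$ points such that for all $f\in X_N$
\begin{equation}\label{MZ}
(1-\delta)\|f\|_2^2\le\frac1m\sum_{j=1}^m|f(\xi^j)|^2\le(1+\delta)\|f\|_2^2 .
\end{equation}
\end{Theorem}

The lower bounds are as follows.

\begin{Theorem}\label{T3}
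Let $t\ge1$, $0<\tau<t$ and $0<A<B$. For all large $N$ there is a real orthonormal system of $N$ functions on a finite probability space, satisfying Condition E with the constant $t$, for which the inequalities
\begin{equation}\label{AB}
A^2\|f\|_2^2\le\la\sum_{j=1}^m|f(\xi^j)|^2\le B^2\|f\|_2^2,\qquad f\in X_N,
\end{equation}
imply $\la\le(B-A)^2/(4\tau^2N)$ and $m\ge A^2/\la$.
\end{Theorem}

Take $A=1-\ep$, $B=1+\ep$. We see that for every $t$ and $\ep$ the weight in \eqref{main} cannot be increased by a constant factor. Moreover, any common weight requires $m\ge(1-\ep)^2\tau^2N/\ep^2$, so the number of points in Theorem \ref{T1} is asymptotically optimal as $\ep\to0$. For \eqref{MZ}, Theorem \ref{T3} gives $m\ge2(1+\sqrt{1-\delta^2})\tau^2N\delta^{-2}$. Thus the constant $4$ in Theorem \ref{T2} is optimal.

\medskip
{\bf II. Prescribed weights.} Without Condition E, Theorem \ref{T1} gives discretization with weights fixed in advance.

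\begin{Corollary}\label{Cw}
Let $X_N$ be arbitrary, $k:=\sum_i|u_i|^2$ and $0<\ep<1$. There exist $m\le(1+\ep)N/\ep^2$ points with $k(\xi^j)>0$ such that
$$(1-\ep)^2\|f\|_2^2\le\ep^2\sum_{j=1}^m\frac{|f(\xi^j)|^2}{k(\xi^j)}\le(1+\ep)^2\|f\|_2^2,\qquad f\in X_N.$$
\end{Corollary}

{\bf Novelty and impact.} The two-sided equal-weight theorems known to us are sharp at best in order. Theorem \ref{T1} has the Marchenko--Pastur constants on both sides at once. It rests on Lemma \ref{ML}, which also lowers the constant in the rank-one matrix discrepancy theorem from $3$ to the optimal value $2$ (Corollary \ref{two}). The proof of the lemma is elementary. It uses neither the solution of the Kadison--Singer problem nor the theory of stable polynomials.

One question remains open: can the term $N/\ep$ in Theorem \ref{T1} be removed? That is, for each $m>t^2N$, are there $m$ points with weights $1/m$ and constants $(1\pm t\sqrt{N/m})^2$? Theorem \ref{T1} gives these weights and constants with at most $\sqrt{Nm}/t$ extra points. Theorem \ref{T2} gives an asymptotic form of a positive answer.

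\subsection{Historical comments on discretization with equal weights}

Our starting point is the following result.

\begin{Theorem}[\cite{LT}]\label{TLT}
Under Condition E there exist $m\le C_1t^2N$ points such that
$$C_2\|f\|_2^2\le\frac1m\sum_{j=1}^m|f(\xi^j)|^2\le C_3t^2\|f\|_2^2,\qquad f\in X_N,$$
with absolute positive constants $C_1,C_2,C_3$.
\end{Theorem}

It is now known that \eqref{MZ} holds with $m\le Ct^2N\delta^{-2}$ for an absolute constant $C$. See Kosov \cite{Kos}, the related results of Friedland and Youssef \cite{FY} and Bownik \cite{Bo}, and the recent account by Dai and Kosov \cite[Remarks 1.4 and 1.6]{DK}. These arguments iterate the theorem of Marcus, Spielman and Srivastava \cite{MSS}. Theorems \ref{T2} and \ref{T3} identify the best asymptotic value of $C$ as $4$.

Each side separately was understood better. With $m>N$ points and weights $1/m$, the upper constant $(1+\sqrt{N/m})^2$ follows from \cite[Theorem 1.4]{MSS}. The lower constant $(1-\sqrt{N/m})^2$ is obtained in \cite{CDKU}. The two results use different sets of points.

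\subsection{Historical comments on weighted discretization}

Batson, Spielman and Srivastava \cite{BSS} obtained both constants $(1\pm\sqrt{N/m})^2$ with $m$ points and unequal weights produced by their algorithm; see \cite{CDKU} for general measure spaces. For $t=1$, Theorem \ref{T1} gives the same accuracy with equal weights and at most $1+\ep$ times as many points.

Bartel \cite{Ba} proved lower bounds of the right order for arbitrary weights. For large $N$ and small $\delta$ they require about $N\delta^{-2}$ points in \eqref{MZ}. For equal weights, Theorem \ref{T3} raises this to about $4t^2N\delta^{-2}$.

\section{Main lemma}\label{A}

We write $|v|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\preceq$ for the usual order on Hermitian matrices.

Let $\zeta_1,\dots,\zeta_M$ be real random variables with finitely many values, mean zero and variances $\sigma_1,\dots,\sigma_M$. An \emph{outcome} is a vector $(z_1,\dots,z_M)$ in which each $z_j$ is a value of $\zeta_j$. Kyng, Luh and Song \cite{KLS} proved that for any vectors $v_j\in\bbC^N$ some outcome satisfies
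\begin{equation}\label{KLS}
\Big\|\sum_jz_jv_jv_j^*\Big\|\le C\Big\|\sum_j\sigma_j|v_j|^2v_jv_j^*\Big\|^{1/2}
\end{equation}
with $C=4$. Xie, Xu and Zhu \cite{XXZ} obtained $C=3$.

\begin{Lemma}[Main lemma]\label{ML}
For any $v_1,\dots,v_M\in\bbC^N$ and $w_1,\dots,w_M\in\bbC^{N'}$ there is an outcome such that
\begin{align}
\sum_jz_jv_jv_j^*&\preceq I+\sum_j\sigma_j|w_j|^2v_jv_j^*,\label{up}\\
-\sum_jz_jw_jw_j^*&\preceq I+\sum_j\sigma_j|v_j|^2w_jw_j^*,\label{low}\\
\sum_jz_j&\le\sum_j\sigma_j|w_j|^2.\label{count}
\end{align}
\end{Lemma}

\begin{Corollary}\label{two}
Some outcome satisfies \eqref{KLS} with $C=2$. In particular, if $\sum_jv_jv_j^*=I$ and $|v_j|^2\le\ep$, then there is a partition $J_1\cup J_2$ of the indices with
$$\Big\|\sum_{j\in J_i}v_jv_j^*\Big\|\le\frac12+\sqrt\ep,\qquad i=1,2.$$
\end{Corollary}

\begin{proof}
Let $V:=\|\sum_j\sigma_j|v_j|^2v_jv_j^*\|$. The case $V=0$ is trivial. Otherwise apply Lemma \ref{ML} with both families equal to $V^{-1/4}v_j$. For the partition take $\zeta_j=\pm1/2$, so that $V\le\ep/4$.
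\end{proof}

The partition bound of \cite{MSS} is $\frac12+\sqrt{2\ep}+\ep$. The constant $2$ cannot be lowered (Remark \ref{R2}).

Some ingredients of the proof come from earlier work. Averaging a product of two determinants is the device of \cite{KLS}. The coupled right-hand sides of \eqref{up} and \eqref{low} have the form of Lehner's formula \cite{Le}. With a larger coefficient they appear in the potential of Ezeunala and Jiang, see \cite{JSS}. The property in Lemma \ref{L3} below is matrix log-concavity in the sense of Nakano \cite{Ra,CE}; the inequality of \cite{CE} was applied to matrix discrepancy in \cite{BK}. The new step is that this property survives a two-point average of quadratic polynomials. This leads to Lemma \ref{L4}, in which no constant is lost.

\medskip
We first prove \eqref{up} and \eqref{low}. We may assume that all $\sigma_j>0$. Since there are finitely many outcomes, by approximation we may also assume that all $v_j,w_j\ne0$.

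Consider the real space of pairs $X=(Y,Z)$ of Hermitian matrices of sizes $N$ and $N'$. Let $\pa_h$ be the derivative in the direction $h$, and put $\alpha_j:=(v_jv_j^*,0)$, $\beta_j:=(0,w_jw_j^*)$. Define scalar polynomials $F_k$ and Hermitian matrix polynomials $P_k$ by
\begin{align*}
F_0&:=\det Y\det Z,& F_k&:=(1-\sigma_k\pa_{\alpha_k}\pa_{\beta_k})F_{k-1},\\
P_0&:=(\adj Y)\det Z,& P_k&:=(1-\sigma_k\pa_{\alpha_k}\pa_{\beta_k})P_{k-1}.
\end{align*}
Then $x^*P_kx=\pa_{(xx^*,0)}F_k$ for $x\in\bbC^N$. Minors are affine along rank-one directions, so $\pa_{\alpha_j}^2$ and $\pa_{\beta_j}^2$ annihilate all $F_k$ and $P_k$. Consequently, if $h=y\alpha_k-y'\beta_k$ and $yy'=\sigma_k$, then identically
\begin{equation}\label{avg}
F_k=\frac{F_{k-1}(\cdot+h)+F_{k-1}(\cdot-h)}2,\qquad
P_k=\frac{P_{k-1}(\cdot+h)+P_{k-1}(\cdot-h)}2 .
\end{equation}
Introduce the open sets
$$\cO_0:=\{Y\succ0,\ Z\succ0\},\qquad \cO_k:=\{X\in\cO_{k-1}:F_k(X)>0\}.$$

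\begin{Lemma}\label{L2}
The following hold for $0\le k\le M$.

{\rm(a)} $F_k$ vanishes on the boundary of $\cO_k$.

{\rm(b)} On $\cO_k$ we have $P_k\succ0$. For every $j$, the functions $\pa_{\alpha_j}F_k$, $\pa_{\beta_j}F_k$, $\pa_{\alpha_j}\pa_{\beta_j}F_k$ are positive there, and $\pa_{\alpha_j}\pa_{\beta_j}P_k$ is positive semidefinite with kernel $\bbC v_j$.

{\rm(c)} Let $k\ge1$ and $X\in\cO_k$. There is $h=y\alpha_k-y'\beta_k$ with $y,y'>0$, $yy'=\sigma_k$ and $X\pm h\in\cO_{k-1}$. There is also a value $z_k$ of $\zeta_k$ with $X-z_k(\alpha_k-\beta_k)\in\cO_{k-1}$.
\end{Lemma}

\begin{proof}
For $k=0$, (a) is clear and (b) follows by differentiation. In particular,
$$x^*(\pa_{\alpha_j}\pa_{\beta_j}P_0)x=F_0\,(w_j^*Z^{-1}w_j)\big((v_j^*Y^{-1}v_j)(x^*Y^{-1}x)-|v_j^*Y^{-1}x|^2\big).$$

Assume (a) and (b) for $k-1$. Write $F,\alpha,\beta$ for $F_{k-1},\alpha_k,\beta_k$ and let $X\in\cO_k$. For $h=y\alpha-y'\beta$ with $yy'\ge0$, the function
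$$F(X+sh)=F(X)+s(y\pa_\alpha F-y'\pa_\beta F)(X)-s^2yy'\pa_\alpha\pa_\beta F(X)$$
is concave in $s$. So if $F(X+h)>0$, then $F>0$ on the segment $[X,X+h]$, and (a) gives $X+h\in\cO_{k-1}$.

Choose $y,y'>0$ with $yy'=\sigma_k$ and $y\pa_\alpha F(X)=y'\pa_\beta F(X)$. Then $F(X\pm h)=F_k(X)>0$. Also $\E F(X-\zeta_k(\alpha-\beta))=F_k(X)>0$. This proves (c). Statement (b) for $k$ now follows from \eqref{avg}.

Finally, let $X$ lie on the boundary of $\cO_k$, so $F_k(X)\ge0$. If $X\in\cO_{k-1}$, then $F_k(X)\le0$ because $X\notin\cO_k$. Otherwise $X$ lies on the boundary of $\cO_{k-1}$, and $F_k(X)=-\sigma_k\pa_\alpha\pa_\beta F(X)\le0$. This proves (a).
\end{proof}

Let $\pa_1,\pa_2,\dots$ be the derivatives along a basis of the space of pairs, and let $\pa_0$ be the identity operator. For expressions $\theta=\sum_{i\ge0}x_i\pa_i$ and $\theta'=\sum_{i\ge0}x'_i\pa_i$ with constant coefficients in $\bbC^N$, put
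$$P\theta:=\sum_i(\pa_iP)x_i,\qquad \theta'^*P\theta:=\sum_{i,l}x_l'^*(\pa_l\pa_iP)x_i .$$

\begin{Lemma}\label{L3}
If $X\in\cO_k$ and $(P_k\theta)(X)=0$, then $(\theta^*P_k\theta)(X)\le0$.
\end{Lemma}

\begin{proof}
Let $k=0$. After congruence transformations of $Y$ and $Z$ we may take $X=(I,I)$. Let $\pa_i$ be the derivative along $(E_i,E'_i)$. The assumption says that $x_0=-\sum_{i\ge1}(\pa_iP_0)x_i$. Hence at $X$
\begin{align*}
\theta^*P_0\theta&=\sum_{i,l\ge1}x_l^*(\pa_l\pa_iP_0-\pa_lP_0\,\pa_iP_0)x_i\\
&=\sum_{i,l\ge1}\big(x_l^*E_iE_lx_i-\tr(E_iE_l)x_l^*x_i-\tr(E'_iE'_l)x_l^*x_i\big).
\end{align*}
Put $T_{abc}:=\sum_i(E_i)_{ab}(x_i)_c$ and define $T'$ from the $E_i'$ in the same way. The last expression equals
$$\sum T_{abc}\overline{T_{cba}}-\sum|T_{abc}|^2-\sum|T'_{abc}|^2,$$
which is nonpositive by the Cauchy inequality.

Let $k\ge1$ and take $h$ from Lemma \ref{L2}(c). Consider the Hermitian form $Q(\theta,\theta'):=(\theta'^*P_k\theta)(X)$. Denote by $P,\dot P,\ddot P$ the values of $P_k,\pa_hP_k,\pa_h^2P_k$ at $X$. For $x\in\bbC^N$ set $\tau_x:=x\pa_h-(P^{-1}\dot Px)\pa_0$. Then
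$$(P_k\tau_x)(X)=0,\qquad Q(\tau_x,\tau_x)=x^*(\ddot P-\dot PP^{-1}\dot P)x .$$
By Lemma \ref{L2}(b), $\ddot P=-2\sigma_k\pa_{\alpha_k}\pa_{\beta_k}P_k(X)$ is negative semidefinite with kernel $\bbC v_k$. Also $v_k^*\dot Pv_k=-y'\pa_{\alpha_k}\pa_{\beta_k}F_k(X)\ne0$. Therefore $Q$ is negative definite on $\{\tau_x:x\in\bbC^N\}$. We can thus write $\theta=\tilde\theta+\tau_x$, where $\tilde\theta$ is $Q$-orthogonal to this subspace. We have $(P_k\tilde\theta)(X)=0$, and orthogonality then gives $\pa_h(P_k\tilde\theta)(X)=0$.

The function $r(s):=(P_{k-1}\tilde\theta)(X+sh)$ has the form $r_0+r_1s+r_2s^2$. By \eqref{avg},
$$(P_k\tilde\theta)(X+sh)=r_0+r_2+r_1s+r_2s^2 .$$
So $r_0+r_2=r_1=0$, that is, $r(1)=r(-1)=0$. The induction hypothesis therefore applies to $\tilde\theta$ at both points $X\pm h$, and \eqref{avg} gives $Q(\tilde\theta,\tilde\theta)\le0$. Hence $Q(\theta,\theta)=Q(\tilde\theta,\tilde\theta)+Q(\tau_x,\tau_x)\le0$.
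\end{proof}

On $\cO_M$ put $G:=P_M/F_M$, and define $G'$ in the same way with the roles of $Y$ and $Z$ exchanged. These positive definite matrices are the gradients of $\log F_M$ in $Y$ and in $Z$.

\begin{Lemma}\label{L4}
At every $X=(Y,Z)\in\cO_M$,
$$G^{-1}\succeq Y-\sum_j\sigma_j(w_j^*G'w_j)v_jv_j^*,\qquad
G'^{-1}\succeq Z-\sum_j\sigma_j(v_j^*Gv_j)w_jw_j^* .$$
\end{Lemma}

\begin{proof}
By symmetry it suffices to prove the first inequality. We have
\begin{equation}\label{SD}
P_kY-\sum_{j\le k}\sigma_j(\pa_{\beta_j}P_k)v_jv_j^*=F_kI .
\end{equation}
For $k=0$ this is Cramer's rule. To pass from $k-1$ to $k$, apply $1-\sigma_k\pa_{\alpha_k}\pa_{\beta_k}$ and use $\pa_{\beta_k}P_{k-1}=\pa_{\beta_k}P_k$.

Fix $Y$ and $x\in\bbC^N$, and let $\theta:=(Yx)\pa_0-\sum_j\sigma_j(v_jv_j^*x)\pa_{\beta_j}$. By \eqref{SD}, $P_M\theta=F_Mx$ for this $Y$ and all $Z$. Since $\theta$ differentiates only in $Z$, it follows that
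$$\theta^*P_M\theta=F_M\,x^*\Big(Y-\sum_j\sigma_j(w_j^*G'w_j)v_jv_j^*\Big)x .$$
The expression $\theta_0:=\theta-(G(X)^{-1}x)\pa_0$ satisfies $(P_M\theta_0)(X)=0$. By Lemma \ref{L3}, at $X$ we have
$$0\ge\theta_0^*P_M\theta_0=\theta^*P_M\theta-F_M\,x^*G^{-1}x,$$
as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ML}]
Let $Y_0$ and $Z_0$ be the right-hand sides of \eqref{up} and \eqref{low}, and put $X_s:=(Y_0+sI,Z_0+sI)$. Call $s>0$ \emph{good} if $X_s\in\cO_M$, $G(X_s)\preceq I$ and $G'(X_s)\preceq I$.

All large $s$ are good, because $F_k(X_s)\sim s^{N+N'}$ for every $k$ and $G,G'=O(1/s)$. If $s$ is good, Lemma \ref{L4} gives $G,G'\preceq(1+s)^{-1}I$, so the set of good $s$ is open. Suppose that $s_0>0$ and all $s>s_0$ are good. For these $s$,
$$\frac d{ds}\log F_M(X_s)=\tr G+\tr G'\le N+N'.$$
Hence $F_M(X_{s_0})>0$. By Lemma \ref{L2}(a), $X_{s_0}\in\cO_M$, and by continuity $s_0$ is good. Thus every $s>0$ is good.

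Applying Lemma \ref{L2}(c) for $k=M,\dots,1$, we find an outcome with $X_s-\sum_jz_j(\alpha_j-\beta_j)\in\cO_0$. One outcome serves for a sequence $s\to0$, and it satisfies \eqref{up} and \eqref{low}.

To add \eqref{count}, take $n$ copies of each $\zeta_j$ and put $\gamma:=n^{-1/2}$. Apply the result just proved to the vectors
$$(v_j\otimes e_i,\sqrt\gamma)\in\bbC^{Nn+1},\qquad w_j\otimes e_i\in\bbC^{N'n},\qquad i=1,\dots,n,$$
where $e_i$ is the standard basis of $\bbC^n$. We obtain $n$ outcomes $(z_{ji})_j$. The diagonal blocks show that each of them satisfies \eqref{up}, and satisfies \eqref{low} with $|v_j|^2+\gamma$ in place of $|v_j|^2$. The last diagonal entry gives
$$\gamma\sum_{i,j}z_{ji}\le1+\gamma n\sum_j\sigma_j|w_j|^2 .$$
So one of these outcomes satisfies \eqref{count} up to the error $n^{-1/2}$. Let $n\to\infty$ and use again that there are finitely many outcomes.
\end{proof}

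\section{Application to discretization}\label{B}

Put $\bu(x):=(u_1(x),\dots,u_N(x))^T$, so that $\int\bu\bu^*d\mu=I$. Inequalities \eqref{AB} mean that the spectrum of $\la\sum_j\bu(\xi^j)\bu(\xi^j)^*$ lies in $[A^2,B^2]$.

\begin{proof}[Proof of Theorem \ref{T1}]
The mean of a finite-dimensional random vector belongs to the convex hull of its range. Hence there are points $x^1,\dots,x^M$ and numbers $\mu_j>0$ with $\sum\mu_j=1$ and $\sum\mu_j\bu_j\bu_j^*=I$, where $\bu_j:=\bu(x^j)$. The numbers $\kappa_j:=|\bu_j|^2/(t^2N)$ lie in $[0,1]$, and $\sum\mu_j\kappa_j=t^{-2}$. Set $\la:=\ep^2/(t^2N)$ and
$$v_j:=\Big(\frac{\la}{\ep(1+\ep)}\Big)^{1/2}\bu_j,\qquad w_j:=\Big(\frac{\la}{\ep(1-\ep)}\Big)^{1/2}\bu_j .$$
Then $a_j:=|v_j|^2=\ep\kappa_j/(1+\ep)$ and $b_j:=|w_j|^2=\ep\kappa_j/(1-\ep)$. Define
$$p_j:=\frac{\mu_j}{\la(1-a_j)(1+b_j)} .$$
We have
\begin{equation}\label{pj}
\la p_j(1+b_j)\le(1+\ep\kappa_j)\mu_j,\qquad \la p_j(1-a_j)\ge(1-\ep)\mu_j .
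\end{equation}

Let $\zeta_j$ be the centered variable for which $p_j+\zeta_j$ takes the values $\lfloor p_j\rfloor$ and $\lceil p_j\rceil$. Its variance is at most $p_j$. Lemma \ref{ML} gives integers $n_j=p_j+z_j\ge0$ with
\begin{align*}
\sum n_jv_jv_j^*&\preceq I+\sum p_j(1+b_j)v_jv_j^*,\\
\sum n_jw_jw_j^*&\succeq-I+\sum p_j(1-a_j)w_jw_j^*,
\end{align*}
and $\sum n_j\le\sum p_j(1+b_j)$. By \eqref{pj},
$$\big(1-\ep-\ep(1-\ep)\big)I\preceq\la\sum n_j\bu_j\bu_j^*\preceq\big(1+\ep+\ep(1+\ep)\big)I$$
and $\sum n_j\le(1+\ep t^{-2})/\la=t^2N/\ep^2+N/\ep$. It remains to take each $x^j$ with multiplicity $n_j$.
\end{proof}

\begin{Remark}
If $\mu$ is uniform on a set of $M\ge t^2N/\ep^2$ points, then the $\xi^j$ can be chosen distinct. Indeed, take $\mu_j=1/M$. Since $(1-a_j)(1+b_j)\ge1$, we get $p_j\le1$.
\end{Remark}

\begin{proof}[Proof of Corollary \ref{Cw}]
Apply Theorem \ref{T1} with $t=1$ to the system $u_i\sqrt{N/k}$ on $\{k>0\}$ with the measure $k\,d\mu/N$.
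\end{proof}

\begin{Remark}\label{sign}
On $\Omega\times\{-1,1\}$, with the uniform measure on the second factor, we can adjoin the function $u_0(x,s):=s$. The enlarged system is orthonormal, $|u_0|=1$, and $\sum_{i=0}^N|u_i|^2\le t^2N+1$. Testing \eqref{AB} on $u_0$ gives $\la m\ge A^2$. For example, Theorem \ref{T1} with $\ep=1/2$ then yields Theorem \ref{TLT} with $m\le6(t^2N+1)$ and with the constants $1/6$ and $9$ in place of $C_2$ and $C_3t^2$.
\end{Remark}

For Theorem \ref{T2} we need finer control of the number of points. The next lemma removes almost all the variance while keeping the sum of the coordinates fixed. Its proof is a variant of the potential method of Ezeunala and Jiang (see \cite{JSS}) and of Kathuria \cite{Kat}, arranged so that the leading constant is not lost.

\begin{Lemma}\label{L5}
For $p,\eta\in(0,1/2]$ there is $\ep_0>0$ with the following property. Let $\ep\le\ep_0$, and let $A_j=v_jv_j^*$, $v_j\in\bbC^N$, satisfy $0<|v_j|\le\ep$ and $p\sum_{j=1}^MA_j\preceq I$. Then there is $x\in[0,1]^M$ with
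$$\sum x_j=pM,\quad \Big\|\sum(x_j-p)A_j\Big\|\le(2+2\eta)\ep,\quad \sum x_j(1-x_j)A_j\preceq2\eta^2I .$$
\end{Lemma}

\begin{proof}
Put $b:=p\eta^2$, $c:=1+\eta$, $\phi(s):=cs(1-s)$ and $\kappa:=\eta\ep^2/(2N)$. Small numbers $\gamma,\theta>0$, depending only on $p$ and $\eta$, will be chosen below.

{\it Step 1. An extremal state.} A \emph{state} consists of $\rho\in\R$, vectors $y^+,y^-\in\R^M$, a vector $x\in[b,1-b]^M$ with $\sum x_j=pM$, and a set $L$ of indices. We require $H_\pm:=\rho I-\sum y_j^\pm A_j\succ0$. With the notation
$$e_j^\pm:=y_j^\pm\mp(x_j-p),\qquad a_j^\pm:=v_j^*H_\pm^{-1}v_j,$$
we also require:

(i) if $j\in L$, then $e_j^\pm\ge\phi(x_j)a_j^\pm$;

(ii) if $j\notin L$, then $e_j^\pm\ge0$, and either $x_j\in\{b,1-b\}$ or $e_j^++e_j^-\ge\theta\phi(x_j)$.

Let $\Psi:=\rho+\kappa\tr(H_+^{-1}+H_-^{-1})$. The choice $x_j=p$, $y_j^\pm=cp\ep$, $\rho=(1+c)\ep$, $L=\{1,\dots,M\}$ has $H_\pm\succeq\ep I$. It is therefore a state, and $\Psi\le(2+2\eta)\ep$. In every state
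\begin{equation}\label{st}
\pm\sum(x_j-p)A_j\preceq\rho I,\qquad \sum(e_j^++e_j^-)A_j\preceq2\rho I .
\end{equation}
It follows that the sublevel sets of $\Psi$ are compact. Among the minimizers of $\Psi$ choose one with the least $n:=|L|$. Then $b<x_j<1-b$ and $a_j^\pm<\theta$ for $j\in L$, since otherwise $j$ could be removed from $L$.

We shall prove that $n<1/\gamma$. This suffices. Indeed, \eqref{st} gives the norm bound, and (ii) together with \eqref{st} gives, for small $\ep$,
$$\sum x_j(1-x_j)A_j\preceq\big(\eta^2+8\ep/\theta+\ep^2/\gamma\big)I\preceq2\eta^2I .$$

{\it Step 2. Conditions at the minimum.} Suppose that $n\ge1/\gamma$. Fix all coordinates outside $L$; from now on indices run over $L$. The inequalities (i) are equalities, for otherwise we could decrease some $y_j^\pm$ and hence $\Psi$. Each $\phi(x_j)a_j^\pm$ has a negative derivative in $\rho$, so the Lagrange multiplier rule applies. There are $\ell_j^\pm\ge0$ such that
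$$\Lambda:=\Psi+\sum_{\pm}\sum_j\ell_j^\pm\big(\phi(x_j)a_j^\pm-e_j^\pm\big)$$
is stationary under variations preserving $\sum x_j$.

Fix a sign and omit it from the notation. Put $\phi_j:=\phi(x_j)$, $\phi'_j:=\phi'(x_j)$ and
$$w_j:=H^{-1/2}v_j,\qquad W:=\kappa H^{-1}+\sum_i\ell_i\phi_iw_iw_i^*,\qquad T_{ij}:=\phi_i|w_i^*w_j|^2 .$$
Stationarity in $y_j$ reads
\begin{equation}\label{ell}
\ell_j=w_j^*Ww_j>\sum_i\ell_iT_{ij}.
\end{equation}
So $T$ is a strict contraction in a weighted $\ell_1$ norm, and $I-T$ is invertible. The equalities (i) therefore define a smooth manifold near our point. For each $z\in\R^L$ with $\sum z_j=0$ it has the tangent vector
$$d\rho=0,\quad dx=z,\quad dy=h,\qquad h=Dz+Th,\quad D:=\operatorname{diag}(\pm1+\phi'_ja_j).$$
The second-order term of $\Lambda$ along this vector is $q_+(z)+q_-(z)$, where
$$q(z)=\tr(WE^2)+\sum_j\ell_j\phi_j'z_j\,w_j^*Ew_j-c\sum_j\ell_ja_jz_j^2,\qquad E:=\sum_jh_jw_jw_j^* .$$
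By minimality, $q_++q_-\ge0$ on the hyperplane $\sum z_j=0$.

{\it Step 3. A negative direction.} Equip $\R^L$ with the inner product $\langle z,z'\rangle_d:=\sum d_jz_jz'_j$, where $d_j:=\ell_ja_j$. Let $B$ be the map $h\mapsto W^{1/2}E$ into matrices with the Hilbert--Schmidt norm, and let $U_{ij}:=|w_i^*w_j|^2/a_i$. Then
$$q(z)=\|Bh\|_{HS}^2+\langle\phi'z,Uh\rangle_d-c\|z\|_d^2,\qquad \|Th\|_d\le\theta\|Uh\|_d .$$
By \eqref{ell} and the bounds $|w_i^*w_j|^2\le a_ia_j$ and $\phi_i\ge b/2$, the Hilbert--Schmidt norms of these operators satisfy
$$\|B\|_{HS}^2=n,\qquad \|U\|_{HS}^2=\sum_{i,j}U_{ij}^2\frac{d_i}{d_j}\le\frac2b\sum_{i,j}\frac{\ell_iT_{ij}}{\ell_j}\le\frac{2n}b .$$
Thus each of $B$ and $U$ has norm at most $R:=(2/(b\gamma))^{1/2}$ on a subspace of codimension at most $\gamma n$.

For both signs, require that $h$ lie in the subspace for $U$ and that $Th$ lie in the subspaces for $U$ and $B$. Require also $\sum z_j=0$. This defines a space $V$ of vectors $z$ of codimension at most $6\gamma n+1\le7\gamma n$.

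Assume that $\omega:=4\theta R^2\le1/4$. Then $|\phi_j'|\le2$ and $|D_{jj}|\le1+2\theta\le2$. For $z\in V$ we have $\|Th\|_d\le\theta R\|h\|_d\le\|h\|_d/2$, whence $\|h\|_d\le4\|z\|_d$. So $BTh$ and $UTh$ have norms at most $\omega\|z\|_d$, and
\begin{equation}\label{q}
q(z)\le(1+\omega)\|BDz\|_{HS}^2+\langle\phi'z,UDz\rangle_d-(c-4\omega)\|z\|_d^2 .
\end{equation}

Add \eqref{q} over both signs and take the trace on $V$ with respect to the weights $d_j^++d_j^-$. The form $\sum_\pm\|BDz\|_{HS}^2$ is nonnegative, and its trace on $\R^L$ is at most $(1+2\theta)^2n$. The sum of the middle forms has trace at most $4\theta n$ on $\R^L$ and Hilbert--Schmidt norm at most $8\sqrt{2n/b}$. Its trace on $V^\perp$ is therefore at most $\sqrt{7\gamma n}\cdot8\sqrt{2n/b}\le30n\sqrt{\gamma/b}$ in absolute value. Altogether,
$$\frac1n\tr_V(q_++q_-)\le(1+\omega)(1+2\theta)^2+4\theta+30\sqrt{\gamma/b}-(c-4\omega)(1-7\gamma).$$
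Since $c>1$, this is negative if we choose first $\gamma$ and then $\theta$ small enough. This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Use the enlarged system of Remark \ref{sign} and put $K:=t^2N+1$. Fix $\eta\le1/2$, let $p:=\eta^2$, and let $\ep$ be small in terms of $\eta$. Theorem \ref{T1} with accuracy $\eta\ep$ gives points $x^1,\dots,x^M$ such that the vectors
$$v_j:=\sqrt\la\,\bu(x^j),\qquad \la:=\frac{\ep^2}{(1+\eta\ep)^2K},$$
satisfy $0<|v_j|\le\ep$ and $(1-4\eta\ep)I\preceq p\sum A_j\preceq I$, where $A_j:=v_jv_j^*$.

Take $x_1,\dots,x_M$ from Lemma \ref{L5}. Apply Corollary \ref{two} to centered variables $\zeta_j$ with $x_j+\zeta_j\in\{0,1\}$. We get a set $J$ for which $S:=\sum_{j\in J}A_j$ satisfies $\|S-\sum x_jA_j\|\le3\eta\ep$. Hence $\|S-I\|\le(2+9\eta)\ep$.

Let $m:=|J|$. The diagonal entry of $S$ corresponding to $u_0$ is $\la m$. That of $\sum x_jA_j$ is $\la pM\in[1-4\eta\ep,1]$. Thus $|\la m-1|\le7\eta\ep$. For small $\ep$ we conclude that
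$$\Big\|\frac S{\la m}-I\Big\|\le(2+17\eta)\ep=:\delta,\qquad m\le\frac{(1+\eta)K}{\ep^2}=(1+\eta)(2+17\eta)^2\frac K{\delta^2}.$$
The first inequality is \eqref{MZ}. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{Lower bounds}\label{C}

We use the Marchenko--Pastur theorem \cite{MP} in the following form. Let $g_i$ be independent standard Gaussian vectors in $\R^N$. Let $n_i\ge0$ be uniformly bounded integers, depending on $N$, with $|\{i:n_i=k\}|/N\to\nu_k<\infty$ for each $k\ge1$. Then the eigenvalue distribution of
$$S_n:=\frac1N\sum_in_ig_ig_i^T$$
converges weakly, in probability, to a measure $\varrho$. Its transform $G(z)=\int(z-x)^{-1}d\varrho(x)$ satisfies
\begin{equation}\label{MP}
z=\frac1{G(z)}+\sum_{k\ge1}\frac{k\nu_k}{1-kG(z)},\qquad z\notin\R .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
It suffices to obtain the bound on $\la$. The bound on $m$ then follows by adjoining $u_0$, as in Remark \ref{sign}, to an example in dimension $N-1$ with a slightly larger $\tau$.

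Let $M:=N^3$ and $R:=4B^2/(B-A)^2$. Call $n\in\{0,1,2,\dots\}^M$ \emph{admissible} if $n_i\le R$ and $\sum n_i\le RN$. Fix a sequence of bounded $1$-Lipschitz functions $\varphi_1,\varphi_2,\dots$ that determines weak convergence. With probability tending to one, $g_1,\dots,g_M$ have the following three properties.

(1) $\max_i\big||g_i|^2/N-1\big|\le N^{-1/4}$. This is the standard Gaussian tail bound.

(2) $I/N=\sum\mu_ig_ig_i^T/|g_i|^2$ for a probability vector $(\mu_i)$. Otherwise, by separation, there is a traceless symmetric $T\ne0$ with $g_i^TTg_i<0$ for all $i$. For a fixed such $T$, the variable $Q=g_1^TTg_1$ has mean zero and $\E Q^4\le15(\E Q^2)^2$, so $\mathbb P(Q>0)\ge1/60$. The sets $\{g:g^TTg>0\}$ form a class of Vapnik--Chervonenkis dimension at most $N^2$. By the uniform law of large numbers \cite{VC}, with probability tending to one each of them contains one of the $N^3$ vectors.

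(3) For all admissible $n$ and all $k\le N$, the quantity $N^{-1}\tr\varphi_k(S_n^{1/2})$ is within $N^{-1/4}$ of its mean. Indeed, by the Hoffman--Wielandt inequality for singular values, it is a $(\sqrt R/N)$-Lipschitz function of $(g_i)$. By Gaussian concentration a larger deviation has probability at most $2\exp(-N^{3/2}/(2R))$. There are at most $(M+1)^{RN}$ admissible $n$, so a union bound applies.

For each large $N$ fix such vectors. On $\Omega:=\{0,1,\dots,M\}$ define
$$\mu(0):=1-t^{-2},\quad\bu(0):=0,\qquad \mu(i):=t^{-2}\mu_i,\quad\bu(i):=t\sqrt N\,g_i/|g_i| .$$
This is an orthonormal system satisfying Condition E.

Suppose that for infinitely many $N$ we have \eqref{AB} with $\la>(B-A)^2/(4\tau^2N)$. Let $n_i$ be the multiplicity of the point $i\ge1$ and put $s:=1/(\la t^2N)$. The spectrum of $\sum n_ig_ig_i^T/|g_i|^2$ lies in $[A^2s,B^2s]$. Hence $1\le B^2s\le R$ and $n$ is admissible. Pass to a subsequence along which the limits $\nu_k$ exist and these intervals tend to $[l,r]$. Then
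\begin{equation}\label{width}
l>0,\qquad\sqrt r-\sqrt l\le2\tau/t<2 .
\end{equation}

By (3), the eigenvalue distributions of our matrices $S_n$ converge to $\varrho$. By (1), $\varrho$ is supported in $[l,r]$. By continuity, \eqref{MP} holds for real $z\notin[l,r]$; in particular, $kG(z)\ne1$ there whenever $\nu_k>0$. Let $c:=\sum k\nu_k=\lim N^{-1}\tr S_n>0$.

For $z>r$, the function $G$ is positive and continuous and tends to zero at infinity. So $kG<1$ whenever $\nu_k>0$, and
$$z\ge\frac1G+\frac c{1-G}\ge(\sqrt c+1)^2 .$$
For $0<z<l$ we have $G<0$ and
$$0<z\le\frac c{1+|G|}-\frac1{|G|} .$$
This forces $c>1$ and $z\le(\sqrt c-1)^2$. Hence $\sqrt r-\sqrt l\ge2$, contrary to \eqref{width}.
\end{proof}

\begin{Remark}\label{R2}
The constant $2$ in Corollary \ref{two} is optimal. Suppose that \eqref{KLS} can always be achieved with a constant $C$, and let $t=1$, $\la=\ep^2/N$. Rounding the numbers $\mu_j/\la$ from the proof of Theorem \ref{T1} gives \eqref{AB} with $A^2=1-C\ep$ and $B^2=1+C\ep$. Theorem \ref{T3} then yields $\sqrt{1+C\ep}-\sqrt{1-C\ep}\ge2\ep$. Letting $\ep\to0$ gives $C\ge2$.
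\end{Remark}

\end{document}
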